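\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{condition}{Condition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dist}{\operatorname{dist}}

\title{Optimal bounds in Wasserstein distance on the normal approximation\\
of non-smooth convex M-estimators in growing dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
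We show that a normalized M-estimator of $p$ parameters, computed from $n$ i.i.d.\ observations, is within $Cp/\sqrt n$ of the standard Gaussian distribution on $\R^p$ in $L^2$ Wasserstein distance. The loss is convex but need not be differentiable, and $p$ may be as large as a small multiple of $n$. The result applies to quantile regression and to support vector machines, for which linearization gives much weaker bounds. For median regression we prove a matching lower bound in the whole range of $p$, so that $p^2=o(n)$ is the exact condition for the normal approximation of the entire vector. The proof bounds the relative entropy of a randomly tilted estimator.
\end{abstract}

\section{Introduction}

We want to know how far an M-estimator is from being Gaussian, as a function of both the number $n$ of observations and the number $p$ of parameters. Let $X,X_1,\dots,X_n$ be i.i.d.\ with values in a space $\mathcal X$, let $\rho:\R^p\times\mathcal X\to\R$ be measurable and convex in its first variable, and let
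\[
M_n(\theta)=\frac1n\sum_{i=1}^n\rho(\theta,X_i).
\]
Given a compact set $\Theta\subset\R^p$, we consider any measurable $\hat\theta_n\in\Theta$ such that
\begin{equation}\label{eq:est}
M_n(\hat\theta_n)\le\min_{\Theta}M_n+(p/n)^2 .
\end{equation}
Minimizers need not be unique, and the model may be misspecified. Let $\theta_0$ minimize the population risk, let $H$ be the Hessian of this risk at $\theta_0$, and let $\Sigma$ be the covariance of the gradient of $\rho$ at $\theta_0$. For fixed $p$, it is classical that
\begin{equation}\label{eq:W}
W_n=\sqrt n\,\Sigma^{-1/2}H(\hat\theta_n-\theta_0)
\end{equation}
converges in distribution to a standard Gaussian vector $Z$.

Our starting point is the work of Bachoc and Fathi \cite{BF}. For fixed $p$ and three times differentiable $M_n$, they bound the $L^1$ Wasserstein distance between $W_n$ and $Z$ by $n^{-1/2}$ times a power of $\log n$. Their method is to replace $W_n$ by the normalized gradient of $M_n$ at $\theta_0$, and to pay for the norm of the remainder. This is efficient for smooth losses, but not for a loss with a kink, such as that of quantile regression \cite{KB}. There the remainder is of order $n^{-1/4}$ already for $p=1$ \cite{Kiefer}, and the known bounds on its norm are of order $p^{3/4}n^{-1/4}$ up to logarithms \cite{HS,PZ}. They are useless unless $p^3=o(n)$. In contrast, a normalized sum of i.i.d.\ isotropic vectors whose one-dimensional marginals have bounded fourth moments is within $Cp/\sqrt n$ of $Z$ in $L^2$ Wasserstein distance, by a theorem of Bonis \cite{Bonis} (see also \cite{Zhai,EMZ}).

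Our main result, Theorem \ref{thm:main}, is that convex M-estimators satisfy the same bound as sums, however irregular the loss:
\[
\cW_2(W_n,Z)\le C\,\frac p{\sqrt n}\qquad\text{for all }1\le p\le cn ,
\]
up to an exponentially small term involving the size of $\Theta$. The constants do not depend on $p$, and regularity is only required of certain expectations. Theorem \ref{thm:lower} gives a lower bound of the same order, for median regression and every $p$ in such a range.

Let us compare this with earlier work. For smooth losses, Wasserstein bounds of order $n^{-1/2}$ for maximum likelihood are given in \cite{AG}. Over convex sets, Shao and Zhang \cite{SZ} obtain $p^{9/4}/\sqrt n$ for smooth M-estimators and $p^4\log n/\sqrt n$ for Lipschitz estimating equations. More recent results concern general nonlinear statistics \cite{CYZ}, generalized linear models in growing dimension \cite{CD}, and projections of regularized estimators \cite{Louart}. For non-smooth losses, the rate $n^{-1/2}$ is obtained in \cite{BBG} for $p=1$. The closest work is that of Portnoy \cite{Portnoy}, who approximates the density of a regression quantile with relative error $(\log n)^{3/2}/\sqrt n$, for fixed $p$ and under a Cram\'er-type condition on the design. In growing dimension, the classical condition for the normality of a single linear functional of a regression quantile is $p^3(\log n)^2=o(n)$ \cite{Welsh,HS,HTZ}, and one can weaken it by changing to a smoothed estimator \cite{HPTZ}. To our knowledge, the joint distribution of a non-smooth M-estimator had not been approximated at the rate $p/\sqrt n$, nor under the sole growth condition $p^2=o(n)$.

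Our results do not contain those of \cite{BF}. We need convexity and i.i.d.\ observations, so their non-convex, fixed design and dependent examples are not covered.

Section \ref{sec:general} states the conditions and the general bounds, and describes the method and its antecedents. Section \ref{sec:appli} treats regression, classification and optimality. The proofs are in the appendix.

\section{General bounds}\label{sec:general}

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, $B(x,r)$ for a closed ball and $\preceq$ for the order on symmetric matrices. The product $z\cdot x=\sum_jz_jx_j$ is bilinear, also for complex vectors. We let $\gamma$ be the distribution of $Z$.

\subsection{Technical conditions}

Suppose first that $\rho(\cdot,x)$ is of class $C^2$ for every $x$, and set
\[
\psi_\theta=\nabla\rho(\theta,X),\qquad A_\theta=\nabla^2\rho(\theta,X),\qquad
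\varphi(\theta,z)=\E\big(e^{z\cdot\psi_\theta}\big),\qquad J(\theta,z)=\E\big(A_\theta\,e^{z\cdot\psi_\theta}\big).
\]
Fix $L\ge1$. The conditions below are required for all $\theta,\theta'\in B(\theta_0,1/L)$ and all $z\in\mathbb C^p$ with $|z|\le1/L$, and they include the existence of the expectations. The first one says that the score is sub-exponential in every direction.

\begin{condition}\label{c:score}
We have $|\varphi(\theta,z)|\le L$.
\end{condition}

The second one controls the curvature, but only on average. It allows $A_\theta$ to be very large with small probability, which is what happens when a kink is mollified.

\begin{condition}\label{c:curv}
We have $\|J(\theta,z)\|\le L$ and $\|J(\theta,z)-J(\theta',z)\|\le L|\theta-\theta'|$.
\end{condition}

Let $e_k(A)$ be the $k$-th elementary symmetric function of the eigenvalues of $A$. The third condition is automatic when $A_\theta$ has rank at most one, as for any loss that depends on $\theta$ through a single linear predictor. Up to changing $L$, it also follows from Condition \ref{c:score} when $\|A_\theta\|$ is bounded.

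\begin{condition}\label{c:minors}
For real $z$ and $2\le k\le p$, we have $\E\big(e_k(A_\theta)e^{z\cdot\psi_\theta}\big)\le(Lp)^k$.
\end{condition}

The last condition identifies $\theta_0$ and makes the limit non-degenerate.

\begin{condition}\label{c:nondeg}
We have $\E(\psi_{\theta_0})=0$, and the eigenvalues of $H=J(\theta_0,0)$ and of $\Sigma=\Cov(\psi_{\theta_0})$ are at least $1/L$.
\end{condition}

None of these conditions bounds the derivatives of order two or more along a sample path. We can therefore pass to non-differentiable losses by approximation.

\begin{definition}\label{def:adm}
A convex loss $\rho$ is $L$-admissible at $\theta_0$, with matrices $H$ and $\Sigma$, if it is the pointwise limit as $\varepsilon\to0$ of convex $C^2$ losses $\rho_\varepsilon$ that satisfy Conditions \ref{c:score} to \ref{c:nondeg} with the same $L$ and $\theta_0$, and whose matrices $H_\varepsilon$ and $\Sigma_\varepsilon$ converge to $H$ and $\Sigma$.
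\end{definition}

\subsection{Normal approximation in Wasserstein distance and in entropy}

For $q\in\{1,2\}$, let $\cW_q(U,V)$ be the infimum of $(\E|U-V|^q)^{1/q}$ over all couplings of the distributions of $U$ and $V$. Thus $\cW_1\le\cW_2$.

\begin{theorem}\label{thm:main}
Assume that $\rho$ is $L$-admissible at $\theta_0$ and that $B(\theta_0,1/L)\subseteq\Theta\subseteq B(\theta_0,D)$. Consider $\hat\theta_n$ as in \eqref{eq:est} and $W_n$ as in \eqref{eq:W}. There are constants $0<c,C<\infty$, depending only on $L$, such that for $1\le p\le cn$,
\[
\cW_2(W_n,Z)\le C\Big(\frac p{\sqrt n}+De^{-cn}\Big).
\]
\end{theorem}

The second term is negligible unless $D$ is exponentially large. Theorem \ref{thm:main} follows from a stronger fact: after a small displacement, $W_n$ is close to Gaussian in relative entropy. A displacement is needed in general, since $W_n$ may be discrete. For a probability measure $\mu$, let $\Ent(\mu|\gamma)=\int\log(d\mu/d\gamma)\,d\mu$. For a Borel set $S$, let
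\[
\Gamma(S)=\sup_{t>0}\,t^{-1}\,\Prob\big(\dist(Z,\partial S)\le t\big).
\]

\begin{theorem}\label{thm:ent}
Under the assumptions of Theorem \ref{thm:main}, there are $0<c,C<\infty$, depending only on $L$, such that the following holds for $1\le p\le cn$.
\begin{enumerate}
\item There is an event $\cE$, determined by the sample, with $\Prob(\cE^c)\le Ce^{-cn}$, such that conditionally on $\cE$ one can couple $W_n$ with a random vector $V$, of distribution $\mu$, satisfying
\[
\E\big(|W_n-V|^2\,\big|\,\cE\big)\le C\frac{p^2}n\qquad\text{and}\qquad\Ent(\mu|\gamma)\le C\frac{p^2}n .
\]
\item For every Borel set $S\subseteq\R^p$,
\[
|\Prob(W_n\in S)-\gamma(S)|\le C\big(1+\Gamma(S)\big)\frac{p+\log n}{\sqrt n}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
For half-spaces and centered balls, $\Gamma(S)$ is bounded by a numerical constant. Hence the confidence ellipsoids based on $H$ and $\Sigma$ have asymptotically correct coverage when $p^2=o(n)$. For convex sets, $\Gamma(S)\le Cp^{1/4}$ \cite{Ball,Bentkus}, and the approximation is uniform when $p=o(n^{2/5})$. We do not claim that this last exponent is optimal.
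\end{remark}

\begin{remark}
Theorem \ref{thm:main} remains informative when $p^2$ is much larger than $n$. Take $D$ bounded and project an optimal coupling on an orthonormal basis $(u_j)$. This gives $p^{-1}\sum_j\cW_2^2(u_j\cdot W_n,u_j\cdot Z)\le Cp/n$. So, in any basis, most coordinates are nearly Gaussian as soon as $p=o(n)$.
\end{remark}

\subsection{Background and outline of the method}

Let $F=nM_n$, and let $\theta^s$ minimize $F(\theta)-s\cdot\theta$, so that $\nabla F(\theta^s)=s$. If $\xi$ is independent of the sample and has density $K$, a change of variables shows that the density of $\theta^\xi$ is at most
\[
\E\big(K(\nabla F(\theta))\det\nabla^2F(\theta)\big).
\]
Formulas of this Kac--Rice type underlie the saddlepoint approximations of M-estimators in fixed dimension \cite{Field,Skovgaard,JW,AFR}. For regression quantiles, Portnoy \cite{Portnoy} combines an exact density with the Cauchy--Binet formula and a small smoothing. Random linear tilts of the objective are used in \cite{CMS} for another purpose. For sums having a density, saddlepoint errors of order $p^2/n$ are obtained in \cite{Katsevich}. Three observations let us use the formula for irregular losses in high dimension.

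First, $\nabla^2F$ need not concentrate. Its determinant is a sum of non-negative terms, each involving at most $p$ observations. The other $n-p$ observations produce the Gaussian factor. As in Esseen's method \cite{Esseen}, we take $K$ with compactly supported Fourier transform, which removes the need for a Cram\'er condition. The price is a tilt $\xi$ of norm about $p$.

Second, an upper bound on the density is enough, because it bounds the relative entropy. We then use Talagrand's inequality \cite{Talagrand}: if $V$ has distribution $\mu$, then
\begin{equation}\label{eq:T2}
\cW_2^2(V,Z)\le2\Ent(\mu|\gamma).
\end{equation}

Third, the tilt moves the minimizer by only $O(p/n)$. This requires $F$ to grow quadratically from the scale $p/n$ on, around its own random minimizer. A union bound over the possible locations would lose a logarithm. We avoid this by splitting the sample: if one half is irregular at some location, the other half makes it unlikely that the minimizer is there.

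\section{Applications}\label{sec:appli}

In this section $X=(x,y)$, with covariates $x\in\R^p$ and a real response $y$. In each example, for fixed $\theta$ near $\theta_0$, the gradient $\nabla\rho(\theta,X)$ exists almost surely and $m(\theta)=\E(\nabla\rho(\theta,X))$ is continuously differentiable. We let $H$ be the Jacobian of $m$ at $\theta_0$ and $\Sigma=\Cov(\nabla\rho(\theta_0,X))$. We fix $L_0\ge1$ and make two assumptions.

\begin{condition}\label{c:design}
For every unit vector $u$, we have $\E\exp(|u\cdot x|/L_0)\le2$.
\end{condition}

\begin{condition}\label{c:model}
We have $m(\theta_0)=0$ and $B(\theta_0,1/L_0)\subseteq\Theta\subseteq B(\theta_0,D)$, and the eigenvalues of $H$ and $\Sigma$ are at least $1/L_0$.
\end{condition}

Condition \ref{c:design} allows an intercept, discrete covariates and dependent coordinates. It holds with a numerical $L_0$ for isotropic log-concave vectors.

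\subsection{Quantile and robust regression}\label{sec:QR}

Let $\rho(\theta,X)=\ell(y-x\cdot\theta)$, where $\ell$ is convex and $1$-Lipschitz. The choice $\ell(t)=t(\tau-\mathbf 1_{t<0})$ gives quantile regression at level $\tau$. Huber's loss and the loss $(|t|-1)_+$ are other examples. The response needs no moment.

\begin{theorem}\label{thm:QR}
Assume that, given $x$, the response $y$ has a density which is bounded by $L_0$ and is $L_0$-Lipschitz. Assume Conditions \ref{c:design} and \ref{c:model}. Then the conclusions of Theorems \ref{thm:main} and \ref{thm:ent} hold, with constants depending only on $L_0$.
\end{theorem}

\subsection{Logistic regression and support vector machines}\label{sec:class}

Now $y\in\{-1,1\}$, and $\rho(\theta,X)=\ell(w\cdot\theta)$ with $w=yx$. We consider the logistic loss $\ell(t)=\log(1+e^{-t})$ and the hinge loss $\ell(t)=(1-t)_+$, whose fixed-dimensional limit theory is in \cite{Koo}. For the hinge loss, regularity has to come from the covariates, but one direction suffices.

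\begin{theorem}\label{thm:class}
Assume Conditions \ref{c:design} and \ref{c:model}. For the hinge loss, assume also that $|\theta_0|\le L_0$ and that there is a unit vector $u_0$, with $u_0\cdot\theta_0\ge1/L_0$, such that $u_0\cdot w$ has a conditional density bounded by $L_0$ and $L_0$-Lipschitz, given the projection of $w$ on $u_0^\perp$. Then, for both losses, the conclusions of Theorems \ref{thm:main} and \ref{thm:ent} hold, with constants depending only on $L_0$.
\end{theorem}

\subsection{Optimality of the rate}\label{sec:opt}

Fix a distribution function $G$, with a bounded and Lipschitz density, such that $G(t)=\frac12+t+24t^2$ near $0$. Let $x=(1,\tilde x)$ satisfy Condition \ref{c:design}, where $\tilde x$ is centered with identity covariance. Let $y$ be independent of $x$, with distribution function $G$. We consider median regression, $\ell(t)=|t|/2$, on $\Theta=B(0,1)$. Then $\theta_0=0$, $H=I_p$, $\Sigma=I_p/4$ and $W_n=2\sqrt n\,\hat\theta_n$.

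\begin{theorem}\label{thm:lower}
In this model, let $\hat\theta_n$ be any measurable minimizer of $M_n$ on $\Theta$. There are $0<c,C<\infty$, depending only on $G$ and $L_0$, such that for $1\le p\le cn$,
\[
2\frac p{\sqrt n}\le\cW_1(W_n,Z)\le\cW_2(W_n,Z)\le C\frac p{\sqrt n}.
\]
In particular, in this range, either distance tends to zero if and only if $p^2/n\to0$.
\end{theorem}

The obstruction is a bias of order $p/n$ in the intercept. A related bias was found in \cite{Bai} for Gaussian designs with $p$ proportional to $n$. Our proof counts interpolated observations and uses exchangeability, as in conformal prediction \cite{GCC}.

\appendix

\section{Proofs for Section \ref{sec:general}}

The constants $c$ and $C$, and those in $O(\cdot)$, depend only on $L$ and may change from line to line. We always assume $p\le cn$ with $c$ small, so that $n$ is large.

In Lemmas \ref{l:exp} to \ref{l:stab}, $\rho$ is $C^2$ and satisfies Conditions \ref{c:score} to \ref{c:nondeg}. Condition \ref{c:score} gives $\|\Sigma\|\le C$. Hence the change of parameter $\theta\mapsto\Sigma^{1/2}(\theta-\theta_0)$ preserves the assumptions, with larger $L$ and $D$, and it leaves $W_n$ unchanged. So we assume that
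\[
\theta_0=0,\qquad\Sigma=I_p,\qquad W_n=\sqrt n\,H\hat\theta_n .
\]
We write $F=nM_n$, $\Psi=\nabla F$ and $m(\theta)=\E(\psi_\theta)$. For real $z$, we let $\E_{\theta,z}$ be the expectation under which the observations are i.i.d.\ with density $e^{z\cdot\psi_\theta}/\varphi(\theta,z)$ relative to the distribution of $X$. Under it, $\Sigma_{\theta,z}$ is the covariance of $\psi_\theta$ and $H_{\theta,z}=J(\theta,z)/\varphi(\theta,z)$ is the mean of $A_\theta$.

\begin{lemma}\label{l:exp}
There is a constant $0<\bar r\le1/L$ such that the following holds for $|\theta|\le\bar r$, with $\eta=m(\theta)$.
\begin{enumerate}
\item[(i)] The map $m$ is injective and $C^1$ on $B(0,\bar r)$, with Jacobian $J(\theta,0)$. Moreover $|\eta-H\theta|\le L|\theta|^2$ and $c|\theta|\le|\eta|\le C|\theta|$.
\item[(ii)] For $z\in\{0,-\eta\}$, we have $|z|\le1/L$, $\varphi(\theta,z)\ge1/2$, $\Sigma_{\theta,z}\succeq I_p/2$ and $H_{\theta,z}\succeq I_p/(2L)$. Under $\E_{\theta,z}$, the centered fourth moment of $u\cdot\psi_\theta$ is at most $C$ for every unit vector $u$.
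\item[(iii)] There are a vector $b$ with $|b|\le Cp$ and a homogeneous cubic polynomial $T$ with $|\nabla T(v)|\le C|v|^2$, both independent of $\theta$, such that
\begin{align*}
\log\varphi(\theta,-\eta)&=-\tfrac12|\eta|^2+T(\eta)+O(|\eta|^4),\\
\log\frac{\det H_{\theta,-\eta}}{\det J(\theta,0)\,(\det\Sigma_{\theta,-\eta})^{1/2}}&=b\cdot\eta+O(p|\eta|^2).
\end{align*}
\end{enumerate}
\end{lemma}

\begin{proof}
By Cauchy's formula, a bounded holomorphic function on a Euclidean ball of $\mathbb C^p$ has derivatives of any fixed order that are bounded, as multilinear forms, on the ball of half the radius. The bounds do not depend on $p$. Since $\varphi(\theta,0)=1$, we get $|\varphi-1|\le1/2$ for $|z|\le c$, and $\Lambda=\log\varphi$ is holomorphic and bounded there.

We have $\E(\Tr(A_\theta)|e^{z\cdot\psi_\theta}|)\le Lp$. We can thus integrate along segments in $\theta$ and use Fubini's theorem, which gives
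\[
\nabla m(\theta)=J(\theta,0),\qquad\nabla_\theta\Lambda(\theta,z)=J(\theta,z)z/\varphi(\theta,z).
\]
The first identity and Conditions \ref{c:curv} and \ref{c:nondeg} prove (i). The second shows that $\Lambda$, $\nabla_\theta\Lambda$ and $J/\varphi$ are bounded and Lipschitz in $\theta$, uniformly in complex $z$ with $|z|\le c$. By Cauchy's formula, so are their derivatives in $z$ of order at most four, on a smaller ball. The derivatives of $\Lambda$ in $z$ are the cumulants of $\psi_\theta$ under $\E_{\theta,z}$, so (ii) follows for $\bar r$ small.

Taylor's formula in $z$, and then in $\theta$, gives
\[
\Lambda(\theta,z)=z\cdot\eta+\tfrac12|z|^2+\tfrac12\partial_\theta\partial_z^2\Lambda(0,0)[\theta,z,z]+\tfrac16\partial_z^3\Lambda(0,0)[z,z,z]+O(|z|^4+|\theta|^4).
\]
Substituting $z=-\eta$ and $\theta=H^{-1}\eta+O(|\eta|^2)$ proves the first expansion in (iii). In the same way, each of the matrices $J(\theta,0)^{-1}H_{\theta,-\eta}$ and $\Sigma_{\theta,-\eta}=\partial_z^2\Lambda(\theta,-\eta)$ has the form $I_p+\mathcal L(\eta)+O(|\eta|^2)$ in operator norm, with $\mathcal L$ linear and $\|\mathcal L(\eta)\|\le C|\eta|$. Since $\log\det(I_p+N)=\Tr N+O(p\|N\|^2)$ for $\|N\|\le1/2$, the second expansion follows.
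\end{proof}

\begin{lemma}\label{l:kernel}
There is an even probability density $K$ on $\R^p$, with $\int|s|^2K(s)\,ds\le Cp^2$, that has the following property. Let $Y_1,\dots,Y_k$ be i.i.d.\ with the distribution of $\psi_\theta$ under $\E_{\theta,z}$, for $(\theta,z)$ as in Lemma \ref{l:exp}(ii), and let $S_k$ be their sum. Then
\begin{equation}\label{eq:local}
\sup_{v\in\R^p}\E K(v+S_k)\le(2\pi k)^{-p/2}(\det\Sigma_{\theta,z})^{-1/2}e^{Cp^2/k}.
\end{equation}
If moreover $k\ge p$ and $t\ge p$, then
\begin{equation}\label{eq:ball}
\sup_{v\in\R^p}\Prob(|S_k-v|\le t)\le\big(Ct/\sqrt{pk}\big)^p .
\end{equation}
\end{lemma}

\begin{proof}
Let $\zeta_1,\dots,\zeta_p$ be i.i.d.\ with density proportional to $(\sin(t/4)/t)^4$. They have finite variance, and their characteristic function vanishes outside $[-1,1]$. For a small constant $a>0$, let $K$ be the density of $\xi=a^{-1}\sqrt p\,(\zeta_1,\dots,\zeta_p)$. Then $\E|\xi|^2\le Cp^2/a^2$, and the Fourier transform of $K$ vanishes outside $B(0,a)$.

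Let $\phi$ be the characteristic function of $Y_1$. From $\cos t\le1-t^2/2+t^4/24$ we get
\[
|\phi(u)|^2=\E\cos(u\cdot(Y_1-Y_2))\le1-u^\top\Sigma_{\theta,z}u+C_0|u|^4,
\]
with $C_0$ independent of $a$. Fourier inversion and the substitution $u=(k\Sigma_{\theta,z})^{-1/2}Z$ give
\[
\E K(v+S_k)\le(2\pi)^{-p}\int_{|u|\le a}|\phi(u)|^k\,du\le(2\pi k)^{-p/2}(\det\Sigma_{\theta,z})^{-1/2}\,\E(e^N),
\]
where $N=\min(2C_0|Z|^4/k,\;C_0a^2|Z|^2)$. Choose $a$ such that $C_0a^2\le1/8$. On $\{|Z|^2\le16p\}$ we have $N\le Cp^2/k$. On the complement,
\[
e^N\le1+Ne^N\le1+Ck^{-1}e^{|Z|^2/4}\le1+Ck^{-1}e^{-2p}e^{3|Z|^2/8}.
\]
Since $\E e^{3|Z|^2/8}=2^p$, we obtain $\E(e^N)\le e^{Cp^2/k}+C/k$, which proves \eqref{eq:local}.

Take $\xi$ independent of $S_k$. As $\Prob(|\xi|\le Cp)\ge1/2$, we have $\Prob(|S_k-v|\le t)\le2\Prob(|S_k+\xi-v|\le Ct)$. By \eqref{eq:local}, the density of $S_k+\xi$ is at most $(C/\sqrt k)^p$. A ball of radius $Ct$ has volume at most $(C't/\sqrt p)^p$, and \eqref{eq:ball} follows.
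\end{proof}

\begin{lemma}\label{l:det}
Let $A_1,\dots,A_n$ be i.i.d.\ symmetric non-negative $p\times p$ matrices with invertible mean $\bar A$. Then $\det(\sum_iA_i)$ is a finite sum of non-negative terms, each of which is a function of a fixed set of at most $p$ of these matrices. Moreover,
\[
\E\det\Big(\sum_{i=1}^nA_i\Big)\le n^p\det(\bar A)\exp\Big(\sum_{k=2}^pn^{1-k}\|\bar A^{-1}\|^k\,\E\,e_k(A_1)\Big).
\]
\end{lemma}

\begin{proof}
Since $e_k(\bar A^{-1/2}A_1\bar A^{-1/2})\le\|\bar A^{-1}\|^ke_k(A_1)$, we may assume $\bar A=I_p$. Write a spectral decomposition $A_i=\sum_{a=1}^pv_{ia}v_{ia}^\top$. By the Cauchy--Binet formula, $\det(\sum_iA_i)$ is the sum, over all choices of $p$ distinct pairs $(i,a)$, of the squared volume spanned by the corresponding vectors $v_{ia}$. Let $d_{\mathbf k}$ collect the choices in which each $i$ is used $k_i$ times. Then $d_{\mathbf k}\ge0$, and $d_{\mathbf k}$ depends only on the $A_i$ with $k_i>0$. This proves the first claim.

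Let $I_1=\{i:k_i=1\}$, $I_2=\{i:k_i\ge2\}$ and $j=|I_1|=p-\sum_{i\in I_2}k_i$. Consider first the vectors coming from $I_2$. By Hadamard's inequality, the sum of their squared volumes over all choices is at most $\prod_{i\in I_2}e_{k_i}(A_i)$. Now add the vectors coming from $I_1$ one at a time. Each multiplies the squared volume by its squared distance to the span of the previous ones. For a fixed subspace $E$, we have $\E\sum_a\dist(v_{ia},E)^2=p-\dim E$. By independence,
\[
\E(d_{\mathbf k})\le j!\prod_{i\in I_2}\E\,e_{k_i}(A_1).
\]
Given $I_2$ and $(k_i)_{i\in I_2}$, there are at most $\binom nj\le n^j/j!$ choices of $I_1$. Summing gives the bound $n^p\big(1+\sum_{k\ge2}n^{-k}\E\,e_k(A_1)\big)^n$.
\end{proof}

\begin{lemma}\label{l:dens}
Let $\Pi(v)=T(v)+b\cdot v$ and $U(v)=\Pi(v)/\sqrt n+C(|v|^4+p^2)/n$, with $C$ large enough. For $|\theta|\le\bar r$ and $v=\sqrt n\,m(\theta)$,
\[
\E\Big(K(\Psi(\theta))\,e^{-m(\theta)\cdot\Psi(\theta)}\det\nabla^2F(\theta)\Big)\le n^{p/2}\det J(\theta,0)\;(2\pi)^{-p/2}e^{-|v|^2/2+U(v)} .
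\]
\end{lemma}

\begin{proof}
With $z=-m(\theta)$, the left-hand side equals $\varphi(\theta,z)^n\,\E_{\theta,z}\big(K(\Psi(\theta))\det\nabla^2F(\theta)\big)$. Expand the determinant as in Lemma \ref{l:det}. For each term, condition on $p$ observations that determine it, and apply \eqref{eq:local} to the sum of the other $n-p$ scores. Summing the terms again, we obtain the upper bound
\[
\varphi(\theta,z)^n\;\E_{\theta,z}\big(\det\nabla^2F(\theta)\big)\;(2\pi(n-p))^{-p/2}(\det\Sigma_{\theta,z})^{-1/2}e^{Cp^2/n}.
\]
By Lemma \ref{l:det}, Lemma \ref{l:exp}(ii) and Condition \ref{c:minors},
\[
\E_{\theta,z}\big(\det\nabla^2F(\theta)\big)\le n^p\det(H_{\theta,z})\exp\Big(\sum_{k\ge2}n^{1-k}(Cp)^k\Big)\le n^p\det(H_{\theta,z})\,e^{Cp^2/n}.
\]
Also $(1-p/n)^{-p/2}\le e^{Cp^2/n}$. We conclude by Lemma \ref{l:exp}(iii), with $\eta=v/\sqrt n$.
\end{proof}

We turn to the stability of the minimizer. For $I\subseteq\{1,\dots,n\}$, let $F_I=\sum_{i\in I}\rho(\cdot,X_i)$. Given a center $\theta$, let
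\[
\cD_I(v)=F_I(\theta+v)-F_I(\theta)-v\cdot\nabla F_I(\theta),
\]
which is convex and non-negative. With $\delta=1/(32L)$, we say that $I$ is \emph{regular at $(\theta,r)$} if
\[
\sup_{|v|\le4r}\Big|\cD_I(v)-\tfrac12|I|\,v^\top Hv\Big|\le\delta|I|r^2 .
\]
A disjoint union of regular sets is regular. By convexity, regularity implies
\begin{equation}\label{eq:osc}
|\nabla F_I(\theta+v)-\nabla F_I(\theta)|\le C|I|r\qquad\text{for }|v|\le2r .
\end{equation}
The next lemma is a quantitative form of the convexity lemma of \cite{Pollard}. It is important that the exponent is $nr$ and not $nr^2$.

\begin{lemma}\label{l:reg}
There is a constant $0<r_0\le\bar r/13$ such that, for $|\theta|\le r_0$, $0<r\le r_0$ and $|I|\ge n/3$, the probability that $I$ is not regular at $(\theta,r)$ is at most $C^pe^{-cnr}$.
\end{lemma}

\begin{proof}
Fix $v$ with $0<|v|\le12r$. By Condition \ref{c:curv},
\[
\E\,\cD_{\{i\}}(v)=\int_0^1(1-t)\,v^\top J(\theta+tv,0)v\,dt
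\]
is within $\delta r^2/4$ of $v^\top Hv/2$, if $r_0$ is small enough.

Let $u=v/|v|$ and $Y=u\cdot(\psi_{\theta+v}-\psi_\theta)$, which is non-negative by convexity. With $\lambda=1/L$, Condition \ref{c:curv} at $z=\pm\lambda u$ gives
\[
\E\big(\sinh(\lambda u\cdot\psi_{\theta+v})-\sinh(\lambda u\cdot\psi_\theta)\big)=\lambda\int_0^{|v|}\E\big(u^\top A_{\theta+tu}u\,\cosh(\lambda u\cdot\psi_{\theta+tu})\big)\,dt\le|v| .
\]
For $t'\ge t$ we have $\sinh t'-\sinh t\ge2\sinh((t'-t)/2)$. Hence $\E\sinh(\lambda Y/2)\le6r$, and so $\E(Y^2e^{\lambda Y/4})\le Cr$. By convexity again, $N_i=\cD_{\{i\}}(v)/r$ lies between $0$ and a copy of $12Y$. Therefore $\log\E e^{t(N_i-\E N_i)}\le Crt^2$ for $|t|\le c$. Chernoff's bound now yields
\begin{equation}\label{eq:point}
\Big|\cD_I(v)-\tfrac12|I|\,v^\top Hv\Big|\le\tfrac12\delta|I|r^2
\end{equation}
with probability at least $1-2e^{-cnr}$.

For $0<\beta\le1$, take a $\beta r$-net of $B(0,12r)$ with at most $(25/\beta)^p$ points, and suppose that \eqref{eq:point} holds on it. The convex hull of the net contains $B(0,6r)$, so $0\le\cD_I\le C|I|r^2$ on this ball. Hence $\cD_I$ is $C|I|r$-Lipschitz on $B(0,5r)$, with $C$ independent of $\beta$. If $\beta$ is a small enough constant, this shows that $I$ is regular. A union bound concludes the proof.
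\end{proof}

\begin{lemma}\label{l:stab}
There are a constant $c_1>0$, an event $\cE_0$ and a random variable $\Delta\ge p/n$, both determined by the sample, such that
\begin{equation}\label{eq:tail}
\Prob(\cE_0^c)\le Ce^{-cn},\qquad\Prob(\Delta>t)\le Ce^{-cnt}\quad\text{for }t\ge Cp/n,
\end{equation}
and such that the following holds on $\cE_0$.
\begin{enumerate}
\item[(i)] For $|s|\le c_1n$, the function $F(\theta)-s\cdot\theta$ attains its minimum on $\R^p$. Its minimizer $\theta^s$ of least norm lies in $B(0,r_0)$, and $|\theta^s-\theta^0|+|\theta^s|^2\le C(\Delta+|s|/n)$.
\item[(ii)] Every $\theta\in\Theta$ with $F(\theta)\le\min_\Theta F+2p^2/n$ satisfies $|\theta-\theta^0|+|\theta|^2\le C\Delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Localization.} Let $r\le r_0$. Suppose that the whole sample is regular at $(0,r)$, and that $|\Psi(0)|$ and $|s|$ are at most $nr/(16L)$. Then
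\begin{equation}\label{eq:loc}
F(v)-s\cdot v-F(0)\ge nr^2/(4L)
\end{equation}
for $|v|=r$, and hence for $|v|\ge r$ by convexity. Since $\log\varphi(0,z)\le C|z|^2$ for $|z|\le c$, Chernoff's bound and a $1/2$-net of the sphere give $\Prob(|\Psi(0)|>nr/(16L))\le5^pe^{-cnr^2}$.

Split the sample into two halves $I$ and $I'$, each of size at least $n/3$. Let $c_1=r_0/(16L)$, and let $\cE_0$ be the event that both halves are regular at $(0,r_0)$ and $|\Psi(0)|\le c_1n$. By Lemma \ref{l:reg}, $\Prob(\cE_0^c)\le C^pe^{-cn}$, which gives the first part of \eqref{eq:tail}. On $\cE_0$, by \eqref{eq:loc} with $r=r_0$, the points $\theta^s$ in (i) exist, and they and the points $\theta$ in (ii) lie in $B(0,r_0)\subseteq\Theta$. Using \eqref{eq:loc} with $r=\sqrt t$ when $t\le r_0^2$, we also get
\begin{equation}\label{eq:theta0}
\Prob(\cE_0,\ |\theta^0|^2>t)\le Ce^{-cnt}\qquad\text{for }t\ge Cp/n .
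\end{equation}

\emph{Quadratic growth.} Let $r_j=2^{-j}r_0$. Let $\mathcal N_0=\{0\}$ and, for $j\ge1$, let $\mathcal N_j$ be a maximal $r_j$-separated subset of $B(0,r_0)$. On $\cE_0$, let $\vartheta_j$ be a point of $\mathcal N_j$ nearest to $\theta^0$, so that $|\vartheta_j-\theta^0|\le r_j$. Let $j^*$ be the least $j\ge1$ such that either $r_j<p/n$ or one of the halves is not regular at $(\vartheta_j,r_j)$. Set $R=r_{j^*-1}$.

Take $j<j^*$ and $r_j\le|v|\le2r_j$. By the minimality of $\theta^0$ and the regularity at $(\vartheta_j,r_j)$,
\[
F(\theta^0+v)-F(\theta^0)\ge F(\theta^0+v)-2F(\theta^0+v/2)+F(\theta^0)\ge\frac n4v^\top Hv-4\delta nr_j^2 .
\]
It follows that
\[
F(\theta^0+v)-F(\theta^0)\ge\frac n{8L}|v|^2\qquad\text{for }R\le|v|\le2r_0 .
\]
Since $F(\theta^s)-F(\theta^0)\le|s|\,|\theta^s-\theta^0|$, we get $|\theta^s-\theta^0|\le\max(R,8L|s|/n)$. Similarly, $|\theta-\theta^0|\le\max(R,Cp/n)$ for $\theta$ as in (ii). All these points are in $B(0,r_0)$, so (i) and (ii) hold with $\Delta=p/n+(R+|\theta^0|^2)\mathbf 1_{\cE_0}$.

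\emph{The tail of $R$.} Let $j\ge1$ with $r_j\ge p/n$, and suppose that $\cE_0$ holds and $j^*=j$. Both halves are regular at $(\vartheta_{j-1},r_{j-1})$. The ball $B(\vartheta_{j-1},2r_{j-1})$ contains $\vartheta_j$ and $\theta^0$, and $\Psi(\theta^0)=0$. So \eqref{eq:osc} gives $|\Psi(\vartheta_j)|\le Cnr_j$. In addition, one of the halves is not regular at $(\vartheta_j,r_j)$.

Now fix a deterministic $\vartheta\in\mathcal N_j$. Condition on the observations in $I$, and apply \eqref{eq:ball} to $\nabla F_{I'}(\vartheta)$. With Lemma \ref{l:reg}, this gives
\[
\Prob\big(I\text{ is not regular at }(\vartheta,r_j),\ |\Psi(\vartheta)|\le Cnr_j\big)\le C^pe^{-cnr_j}\big(Cr_j\sqrt{n/p}\big)^p .
\]
The same holds with the halves exchanged. If $|\theta^0|^2\le r_j$, then $\vartheta_j\in B(0,2\sqrt{r_j})$, and this ball contains at most $(C/\sqrt{r_j})^p$ points of $\mathcal N_j$. By a union bound and \eqref{eq:theta0}, when $r_j\ge C'p/n$ with $C'$ large enough,
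\[
\Prob(\cE_0,\ j^*=j)\le Ce^{-cnr_j}+(Cnr_j/p)^{p/2}e^{-cnr_j}\le Ce^{-cnr_j/2}.
\]
Summing over the $j$ with $2r_j>t$ and using \eqref{eq:theta0} once more proves \eqref{eq:tail}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ent}]
\emph{Step 1: reduction to a smooth loss.} Take $\rho_\varepsilon$ as in Definition \ref{def:adm}, with empirical mean $M_{n,\varepsilon}$. Pointwise convergence of finite convex functions is uniform on compact sets. Hence we can fix $\varepsilon$ so small that the event
\[
\cE_1=\Big\{\sup_\Theta|M_{n,\varepsilon}-M_n|\le\tfrac12(p/n)^2\Big\}
\]
has probability at least $1-e^{-n}$, and that replacing $(H,\Sigma)$ by $(H_\varepsilon,\Sigma_\varepsilon)$ changes $W_n$ by at most $n^{-1/2}$. From now on, $F$, $\Psi$, $m$, $H$, $\cE_0$ and $\Delta$ refer to $\rho_\varepsilon$, normalized as above. Let $\cE=\cE_0\cap\cE_1$. On $\cE$, Lemma \ref{l:stab}(ii) applies to $\hat\theta_n$. For later use, we note that this gives, in the original parametrization,
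\begin{equation}\label{eq:dev}
\Prob(|\hat\theta_n-\theta_0|^2>t)\le Ce^{-cnt}+Ce^{-cn}\qquad\text{for }t\ge Cp/n .
\end{equation}

\emph{Step 2: the coupling.} Let $\xi$ have density $K$ and be independent of the sample. Let $\Q$ be the probability conditioned on $\cE\cap\{|\xi|\le c_1n\}$. This event has probability $\alpha\ge1-Ce^{-cn}-Cp^2/n^2\ge1/2$. Under $\Q$, the sample has its conditional distribution given $\cE$, and $\xi$ is still symmetric and independent of the sample. By \eqref{eq:tail} and Lemma \ref{l:kernel},
\[
\E_\Q(\Delta^2)\le Cp^2/n^2,\qquad\E_\Q|\xi|^2\le Cp^2 .
\]
Define $V=\sqrt n\,m(\theta^\xi)$, and let $\mu$ be its distribution under $\Q$. By Lemmas \ref{l:exp}(i) and \ref{l:stab},
\begin{equation}\label{eq:couple}
|W_n-V|\le C\,\frac{n\Delta+|\xi|}{\sqrt n},\qquad|V|^2\le C(n\Delta+|\xi|).
\end{equation}
Hence $\E_\Q|W_n-V|^2\le Cp^2/n$ and $\E_\Q|V|^4\le Cp^2$.

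\emph{Step 3: the entropy.} Let $h\ge0$ be measurable. We have $\Psi(\theta^s)=s$, and $\Psi$ is $C^1$ with non-negative Jacobian determinant. By the area formula, on $\cE$,
\[
\int_{|s|\le c_1n}h(\sqrt n\,m(\theta^s))\,e^{-m(\theta^s)\cdot s}K(s)\,ds\le\int_{|\theta|\le r_0}h(\sqrt n\,m(\theta))\,e^{-m(\theta)\cdot\Psi(\theta)}K(\Psi(\theta))\det\nabla^2F(\theta)\,d\theta .
\]
Take expectations, apply Lemma \ref{l:dens}, and make the injective change of variable $v=\sqrt n\,m(\theta)$. We obtain
\[
\E_\Q\big(h(V)\,e^{-m(\theta^\xi)\cdot\xi}\big)\le\frac1\alpha\int h\,e^U\,d\gamma .
\]
Choose $h=e^{g-U}$ with $g$ bounded and measurable. Jensen's inequality gives
\[
\E_\Q\,g(V)-\log\int e^g\,d\gamma\le\E_\Q\,U(V)+\E_\Q\big(m(\theta^\xi)\cdot\xi\big)-\log\alpha .
\]
By the Donsker--Varadhan formula, the supremum of the left-hand side over $g$ is $\Ent(\mu|\gamma)$. This entropy is finite, since $V$ and $\xi$ are bounded under $\Q$.

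Let us bound the three terms on the right. First, $-\log\alpha\le Cp^2/n$. Second, under $\Q$, $\xi$ is centered and independent of $\theta^0$, so that
\[
\E_\Q\big(m(\theta^\xi)\cdot\xi\big)=\E_\Q\big((m(\theta^\xi)-m(\theta^0))\cdot\xi\big)\le C\,\E_\Q\big((\Delta+|\xi|/n)|\xi|\big)\le Cp^2/n .
\]
Third, $\E_\Q\,U(V)\le\E_\Q\,\Pi(V)/\sqrt n+Cp^2/n$. The polynomial $\Pi$ is odd, so $\E\,\Pi(Z)=0$, and it satisfies
\[
|\Pi(v)-\Pi(v')|\le C(p+|v|^2+|v'|^2)\,|v-v'| .
\]
An optimal coupling and the Cauchy--Schwarz inequality thus give $\E_\Q\,\Pi(V)\le Cp\,\cW_2(V,Z)$. With \eqref{eq:T2}, we arrive at
\[
\Ent(\mu|\gamma)\le C\frac{p^2}n+C\frac p{\sqrt n}\Ent(\mu|\gamma)^{1/2}.
\]
Hence $\Ent(\mu|\gamma)\le Cp^2/n$, which proves part 1.

\emph{Step 4: Borel sets.} Let $t_n=(p+\log n)/\sqrt n$. By Pinsker's inequality, $\mu$ is within $Ct_n$ of $\gamma$ in total variation. By \eqref{eq:tail}, for $C'$ large enough, the event $\cE'=\{\sqrt n\,\Delta\le C't_n\}$ has $\Q$-probability at least $1-C/n$. The event $\{|\xi|\le Cp\}$ has $\Q$-probability at least $1/2$ and is independent of the sample. So \eqref{eq:couple} implies, for every $t\ge t_n$,
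\[
\Q\big(\cE',\ \dist(W_n,\partial S)\le t\big)\le2\,\Q\big(\dist(V,\partial S)\le Ct\big)\le C(1+\Gamma(S))\,t .
\]
If $\cE'$ holds and exactly one of $W_n$ and $V$ is in $S$, then $\dist(W_n,\partial S)\le C(t_n+|\xi|/\sqrt n)$. Conditioning on $\xi$ and using the last display, we see that this has $\Q$-probability at most $C(1+\Gamma(S))t_n$. Adding the probabilities of the complements of $\cE$ and $\cE'$, and the total variation bound, proves part 2.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:ent} and \eqref{eq:T2}, the conditional distribution of $W_n$ given $\cE$ is within $Cp/\sqrt n$ of $\gamma$ in $\cW_2$. Since $|W_n|\le C\sqrt nD$, it is also within $C\sqrt nD\,\Prob(\cE^c)^{1/2}\le CDe^{-cn}$ of the distribution of $W_n$.
\end{proof}

\section{Proofs for Sections \ref{sec:QR} and \ref{sec:class}}

\begin{proof}[Proof of Theorems \ref{thm:QR} and \ref{thm:class}]
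We show that $\rho$ is $L$-admissible, with $L$ depending only on $L_0$. For $\varepsilon\le1/2$, let $\ell_\varepsilon$ be the convolution of $\ell$ with a smooth probability density supported in $[-\varepsilon,\varepsilon]$. For the logistic loss, simply take $\ell_\varepsilon=\ell$. In all cases, $|\ell_\varepsilon'|\le1$ and $\int\ell_\varepsilon''\le2$.

Consider the loss built from $\ell_\varepsilon$. Its Hessian has rank at most one, so Condition \ref{c:minors} holds. Condition \ref{c:score} follows from Condition \ref{c:design}. By H\"older's inequality, Condition \ref{c:design} also gives
\begin{equation}\label{eq:mom}
\E\Big(\prod_{j=1}^4(1+|u_j\cdot x|)\;e^{|z\cdot x|}\Big)\le C
\end{equation}
for all complex vectors with $|u_j|\le1$ and $|z|\le c$. We now check Condition \ref{c:curv}, uniformly in $\varepsilon$.

For regression, let $f(\cdot|x)$ be the conditional density of $y$. Then
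\[
J(\theta,z)=\int\ell_\varepsilon''(r)\,\E\Big(xx^\top e^{-\ell_\varepsilon'(r)\,z\cdot x}f(x\cdot\theta+r\,|\,x)\Big)\,dr .
\]
The parameter $\theta$ appears only in $f$, which is bounded and Lipschitz. So \eqref{eq:mom} gives Condition \ref{c:curv}.

For the logistic loss, $J(\theta,z)=\E\big(ww^\top\ell''(w\cdot\theta)e^{\ell'(w\cdot\theta)\,z\cdot w}\big)$. As $\ell'$, $\ell''$ and $\ell'''$ are bounded, \eqref{eq:mom} applies again.

For the hinge loss, let $w'$ be the projection of $w$ on $u_0^\perp$, and let $f(\cdot|w')$ be the conditional density of $u_0\cdot w$. For $|\theta-\theta_0|\le1/(2L_0)$ we have $u_0\cdot\theta\ge1/(2L_0)$. The change of variable $r=w\cdot\theta$ gives
\[
J(\theta,z)=\frac1{u_0\cdot\theta}\int\ell_\varepsilon''(r)\,\E\Big(\bar w\bar w^\top e^{\ell_\varepsilon'(r)\,z\cdot\bar w}f(u_0\cdot\bar w\,|\,w')\Big)\,dr,\qquad\bar w=w'+\frac{r-w'\cdot\theta}{u_0\cdot\theta}\,u_0 .
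\]
Here $r\in[1/2,3/2]$. The vector $\bar w$ and its derivative in $\theta$ along any unit vector are affine functions of $w$, with coefficients bounded in norm by a constant. So \eqref{eq:mom} gives Condition \ref{c:curv} in this case too.

It remains to let $\varepsilon\to0$. For fixed $\theta$ near $\theta_0$, the smoothed score converges almost surely to $\nabla\rho(\theta,X)$ and is dominated by $|x|$. Hence its mean $m_\varepsilon$ converges to $m$, and $\Sigma_\varepsilon\to\Sigma$. The Jacobians of the $m_\varepsilon$ are uniformly bounded and Lipschitz. By the Arzel\`a--Ascoli theorem, $m$ is $C^1$ and $H_\varepsilon\to H$. Finally, subtract $m_\varepsilon(\theta_0)\cdot\theta$ from the smoothed loss, where $m_\varepsilon(\theta_0)\to0$. This centers the score at $\theta_0$, and it multiplies $\varphi$ and $J$ by $e^{-z\cdot m_\varepsilon(\theta_0)}$. For small $\varepsilon$, the resulting losses are as required in Definition \ref{def:adm}.
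\end{proof}

\section{Proofs for Section \ref{sec:opt}}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
The upper bound is Theorem \ref{thm:QR}. For the lower bound, add an independent observation $(x_{n+1},y_{n+1})$. We estimate in two ways the probability
\[
q=\Prob(y_{n+1}\le x_{n+1}\cdot\hat\theta_n)=\E\,G(x_{n+1}\cdot\hat\theta_n).
\]

Let $\tilde\theta$ be the minimizer of least norm of $M_{n+1}$ on $\Theta$. It is a symmetric function of the $n+1$ observations. Let $N_+$, $N_0$ and $N_-$ be the numbers of positive, zero and negative residuals $y_i-x_i\cdot\tilde\theta$. The responses have a density and are independent of the covariates, so $N_0\le p$ almost surely. By \eqref{eq:dev}, $\tilde\theta$ is in the interior of $\Theta$ except with probability $Ce^{-cn}$. In that case, optimality in the intercept gives $N_++N_0\ge N_-$, and so $N_+\ge(n+1)/2-p$.

If $y_{n+1}>x_{n+1}\cdot\tilde\theta$, then $y_{n+1}>x_{n+1}\cdot\hat\theta_n$. Otherwise, some point $\theta'$ of the segment $[\hat\theta_n,\tilde\theta]$ would fit the last observation exactly. By convexity $M_n(\theta')\le M_n(\tilde\theta)$, and we would have $M_{n+1}(\theta')<M_{n+1}(\tilde\theta)$, a contradiction. By exchangeability, it follows that
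\[
q\le1-\frac{\E(N_+)}{n+1}\le\frac12+\frac pn+Ce^{-cn}.
\]

On the other hand, $G(t)\ge\frac12+t+24t^2-C|t|^3$ for all real $t$. Integrating over $x_{n+1}$, and writing $\hat\theta_{n,1}$ for the estimated intercept, we get
\[
q\ge\tfrac12+\E(\hat\theta_{n,1})+24\,\E|\hat\theta_n|^2-C\,\E|\hat\theta_n|^3 .
\]
By \eqref{eq:dev}, $\E|\hat\theta_n|^3\le C(p/n)^{3/2}$. By the upper bound of the theorem,
\[
(\E|W_n|^2)^{1/2}\ge\sqrt p-Cp/\sqrt n\ge\sqrt{p/2},
\]
so that $\E|\hat\theta_n|^2\ge p/(8n)$. Comparing the two estimates of $q$ gives
\[
\E(\hat\theta_{n,1})\le-\frac{2p}n+C\Big(\frac pn\Big)^{3/2}+Ce^{-cn}\le-\frac pn
\]
when $p/n$ is at most a small enough constant. Hence $\cW_1(W_n,Z)\ge2\sqrt n\,|\E(\hat\theta_{n,1})|\ge2p/\sqrt n$.
\end{proof}

\end{document}
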